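# Best constants for Lipschitz extension in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a 1-Lipschitz map from a subset of real hyperbolic space into a Hilbert space, or into any complete CAT(0) space, has a $2\sqrt2$-Lipschitz extension, and that $2\sqrt2$ is best possible in every dimension $n\ge2$. The same number is the exact constant for every Hadamard manifold with sufficiently pinched negative curvature. We also obtain explicit dimension-free bounds under arbitrary pinching, and the bound $3$ for all Hadamard surfaces.

---

A *Hadamard space* is a complete CAT(0) space. A *Hadamard manifold* is a complete, simply connected Riemannian manifold with sectional curvature $K\le0$. For a metric space $X$, let $\Lambda(X)$ be the infimum of the numbers $L$ such that every 1-Lipschitz map from a subset of $X$ into a Hadamard space has an $L$-Lipschitz extension to $X$. Define $\Lambda_2(X)\le\Lambda(X)$ in the same way, allowing only Hilbert spaces as targets.

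Kirszbraun's theorem [K], as generalized by Lang and Schroeder [LS, Theorem A], gives
$$\Lambda(\mathbb R^m)=1 .\tag1$$
For hyperbolic space $\mathbb H^n$ these constants are known to be finite ([LN], [NPSS], [MN]), but to our knowledge their values have not been found, even for $n=2$. Here we determine them. The answer does not depend on the dimension, and it does not change when the curvature is slightly perturbed.

**Theorem.** *There is an absolute constant $b_0>1$ such that every Hadamard manifold $X$ of dimension $n\ge2$ with $-b_0^2\le K\le-1$ satisfies*
$$\Lambda(X)=\Lambda_2(X)=2\sqrt2 .$$
*In particular, this holds for $X=\mathbb H^n$.*

We shall construct the extension one point at a time, in order of distance from a remote center. Each step will be an application of (1) to an auxiliary Euclidean configuration. We start with a standard reduction to finite sets; compare [MN, §1.5].

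**Lemma 1.** *Let $Y$ be a Hadamard space, $S\subset X$ and $f:S\to Y$. Suppose that, for every finite $P\subset X$ and every $\varepsilon>0$, the map $f|_{S\cap P}$ has an $(L+\varepsilon)$-Lipschitz extension to $P$. Then $f$ has an $L$-Lipschitz extension to $X$.*

Assume that $S$ is nonempty, and use only sets $P$ containing a fixed point of $S$. Take the limit of the finite extensions along an ultrafilter for which $P$ exhausts $X$ and $\varepsilon\to0$. This gives an $L$-Lipschitz extension with values in an ultrapower of $Y$. The ultrapower is a Hadamard space containing $Y$ as a closed convex subset, so we may compose with the 1-Lipschitz nearest point retraction onto $Y$ (see [BH, Ch. II.2 and II.3]). In particular, the infimum defining $\Lambda(X)$ is attained.

For $\delta\ge0$ put
$$\varphi_0(\delta)=\delta^2,\qquad \varphi_\kappa(\delta)=\frac2{\kappa^2}\log\cosh(\kappa\delta)\quad(\kappa>0).$$
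These functions are increasing, and
$$\frac{\delta^2}{1+\kappa\delta/2}\le\varphi_\kappa(\delta)\le\delta^2 .\tag2$$
Indeed, after setting $u=\kappa\delta$ and differentiating, (2) follows from $2-8(2+u)^{-2}\le2\tanh u\le2u$. The first of these inequalities is equivalent to $(2+u)^2\le2(e^{2u}+1)$, which is clear from the exponential series.

The kernel $\log\cosh d$ is familiar from the work of Faraut and Harzallah [FH]. In the next lemma we combine it with comparison in the tangent space, which is the device used in [LS].

**Lemma 2.** *Let $N$ be a compact connected Riemannian manifold with sectional curvature at least $-\kappa^2$; in dimension one there is no condition. Given $x_0,x_1,\dots,x_m\in N$, not necessarily distinct, there are vectors $\xi_1,\dots,\xi_m$ in a Euclidean space such that*
$$|\xi_i|^2=\varphi_\kappa(d(x_0,x_i)),\qquad |\xi_i-\xi_j|^2\ge\varphi_\kappa(d(x_i,x_j)).$$

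To see this, let $r_i=d(x_0,x_i)$. Let $v_i$ be the unit initial vector of a minimizing geodesic from $x_0$ to $x_i$, chosen arbitrarily if $r_i=0$. If $\kappa=0$, Toponogov's hinge comparison [P] shows that $\xi_i=r_iv_i$ will do. If $\kappa>0$, write $z_i=\tanh(\kappa r_i)$. The hinge comparison now reads
$$\cosh(\kappa d(x_i,x_j))\le\cosh(\kappa r_i)\cosh(\kappa r_j)\bigl(1-z_iz_j\langle v_i,v_j\rangle\bigr).$$
Both comparisons are immediate for a circle. Taking logarithms and using $\log(1-z)\le-z$, we get
$$\varphi_\kappa(d(x_i,x_j))\le\varphi_\kappa(r_i)+\varphi_\kappa(r_j)-2\kappa^{-2}z_iz_j\langle v_i,v_j\rangle .\tag3$$
Also $\kappa^2\varphi_\kappa(r_i)=-\log(1-z_i^2)\ge z_i^2$. Hence, with orthonormal vectors $\mathbf e_i$ in a new Euclidean factor, we may set
$$\xi_i=\Bigl(\kappa^{-1}z_iv_i,\ \bigl(\varphi_\kappa(r_i)-\kappa^{-2}z_i^2\bigr)^{1/2}\mathbf e_i\Bigr).$$
Then $|\xi_i|^2=\varphi_\kappa(r_i)$, and for $i\ne j$ the right side of (3) equals $|\xi_i-\xi_j|^2$. This proves the lemma.

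Now let $X$ be a Hadamard manifold of dimension $n\ge2$. Given a center $o\in X$, write $t(p)=d(o,p)$. In polar coordinates the metric is $dt^2+g_t$, where the metrics $g_t$ on the sphere of directions increase with $t$. For $p,q\ne o$, let $d_\tau(p,q)$ denote the $g_\tau$-distance between the directions of $p$ and $q$.

Whenever $\tau>0$ is given and $a,a'$ are points with $t(a),t(a')\ge\tau$, we use the notation
$$R=t(a)-\tau,\qquad R'=t(a')-\tau,\qquad \bar R=\frac{R+R'}2,\qquad\delta=d_\tau(a,a').\tag4$$
The following lemma is the main step. It reduces the extension problem to two inequalities for a pair of real functions.

**Lemma 3.** *Let $L>0$, $\kappa\ge0$ and $\tau_0>0$. Let $\alpha,\beta:[0,\infty)\to[0,\infty)$ vanish at $0$ and satisfy*
$$\alpha(r+u)^2+\beta(r+u)^2\le(\alpha(r)+Lu)^2+\beta(r)^2\qquad(r,u\ge0).\tag5$$
*Suppose that, for every center $o$ and every $\tau\ge\tau_0$, the metric $g_\tau$ has sectional curvature at least $-\kappa^2$, and that in the notation (4)*
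$$d(a,a')^2\le L^2\varphi_\kappa(\delta)+(\alpha(R)-\alpha(R'))^2+\beta(R)^2+\beta(R')^2 .\tag6$$
*Then $\Lambda(X)\le L$.*

For the proof, write $\varphi=\varphi_\kappa$ and $\psi=\alpha^2+\beta^2$. Let $f:S\to Y$ be a 1-Lipschitz map into a Hadamard space, and fix a finite set $P\subset X$ and $\varepsilon>0$.

Join every two points of $P$ by a geodesic segment, and choose $o$ at distance at least $\tau_0$ from $P$ and from all these segments. Subdivide the segments so finely that consecutive subdivision points $p,q$, taken in either order, satisfy
$$(t(p)-t(q))^2+d_{t(p)}(p,q)^2\le(1+\varepsilon)^2d(p,q)^2 .\tag7$$
This is possible because the left side is the squared distance in the product metric $dt^2+g_{t(p)}$, and $g_t$ depends continuously on $t$.

Let $Q$ be the finite set consisting of $P$ and the subdivision points. List its points in nondecreasing order of $t$. We define $F(p)\in Y$ successively for all $p\in Q$, including those in $S$, so that
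$$d_Y(F(p),F(q))^2\le L^2\varphi\bigl(d_{t(p)}(p,q)\bigr)+L^2(t(p)-t(q))^2\tag8$$
for every $q\in Q$ preceding $p$, and
$$d_Y(F(p),f(a))^2\le L^2\varphi\bigl(d_{t(p)}(p,a)\bigr)+\psi(t(a)-t(p))\tag9$$
for every $a\in S\cap Q$ not preceding $p$. If $p\in S$, the choice $a=p$ in (9) forces $F(p)=f(p)$.

Suppose this has been done for all points preceding $p$, and put $\tau=t(p)$. Apply Lemma 2 to $g_\tau$, with the direction of $p$ as $x_0$. We obtain a vector $\xi_w$ for the direction of each $w\in Q$.

For $q$ preceding $p$ put $u_q=\tau-t(q)\ge0$. For $a\in S\cap Q$ not preceding $p$ put $R_a=t(a)-\tau\ge0$. With orthonormal vectors $\mathbf e_a$ in a new factor, define
$$\tilde q=(L\xi_q,\,-Lu_q,\,0),\qquad \tilde a=(L\xi_a,\,\alpha(R_a),\,\beta(R_a)\mathbf e_a).$$
We claim that the assignment $\tilde q\mapsto F(q)$, $\tilde a\mapsto f(a)$ does not increase distances, and so in particular is well defined. There are three kinds of pairs.

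First let $q'$ precede $q$, and let $q$ precede $p$. Since $d_{t(q)}\le d_\tau$, inequality (8) at $q$ and Lemma 2 give
$$d_Y(F(q),F(q'))^2\le L^2|\xi_q-\xi_{q'}|^2+L^2(u_q-u_{q'})^2=|\tilde q-\tilde q'|^2 .$$
Next, (9) at $q$, Lemma 2 and (5) give
$$\begin{aligned}d_Y(F(q),f(a))^2&\le L^2|\xi_q-\xi_a|^2+\psi(R_a+u_q)\\&\le L^2|\xi_q-\xi_a|^2+(\alpha(R_a)+Lu_q)^2+\beta(R_a)^2=|\tilde q-\tilde a|^2 .\end{aligned}$$
Finally, for $a\ne a'$, (6) and Lemma 2 give
$$d_Y(f(a),f(a'))\le d(a,a')\le|\tilde a-\tilde a'| .$$
The claim follows.

By (1), the assignment has a 1-Lipschitz extension to the origin. Let $F(p)$ be its value there. The right sides of (8) and (9) are exactly $|\tilde q|^2$ and $|\tilde a|^2$, so the induction continues.

By (2), (7) and (8), $F$ increases the distance between consecutive subdivision points by a factor of at most $(1+\varepsilon)L$. Summing along each segment shows that $F|_P$ is $(1+\varepsilon)L$-Lipschitz. Lemma 1 now gives $\Lambda(X)\le L$.

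To verify (6) we need to estimate distances in $X$. Put
$$\rho(\delta)=2\operatorname{arcsinh}(\delta/2).$$
Since $\delta\ge\rho(\delta)+\rho(\delta)^3/24$, the arithmetic-geometric mean inequality gives
$$\rho(\delta)\le\delta,\qquad\rho(\delta)^2\le\sqrt6\,\delta .\tag{10}$$

**Lemma 4.** *Suppose that $-b^2\le K\le-1$, $\tau>0$ and $c\ge b\coth(b\tau)$. Then $g_\tau$ has sectional curvature at least $1-b^2$, and in the notation (4)*
$$d(a,a')\le2\bar R+\rho(\delta),\tag{11}$$
$$d(a,a')^2\le c^2(R-R')^2+\rho\bigl(e^{c\bar R}\delta\bigr)^2 .\tag{12}$$

By Hessian comparison [P], the principal curvatures of the sphere of radius $t$ lie between $\coth t\ge1$ and $b\coth(bt)$. The Gauss equation gives the first assertion. Since $\frac12\partial_tg_t$ is the second fundamental form, we also have
$$g_t\le e^{2(t-\tau)}g_\tau\quad(t\le\tau),\qquad g_t\le e^{2c(t-\tau)}g_\tau\quad(t\ge\tau).\tag{13}$$

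Let $\theta:[0,\delta]\to S^{n-1}$ be a unit speed $g_\tau$-geodesic from the direction of $a$ to that of $a'$. Represent $\mathbb H^2$ by the metric $dh^2+e^{2h}ds^2$. Map the convex strip $0\le s\le\delta$ into $X$ by sending $(h,s)$ to the point with direction $\theta(s)$ and radius
$$\tau+h/c\quad\text{if }h\ge0,\qquad\max(\tau+h,0)\quad\text{if }h\le0 .$$
By (13), and because $c\ge1$, this map does not increase lengths. Thus $d(a,a')$ is at most the hyperbolic distance $D$ between $(cR,0)$ and $(cR',\delta)$, which is given by
$$\sinh^2\frac D2=\sinh^2\frac{c(R-R')}2+\frac14e^{2c\bar R}\delta^2 .$$
The derivative of $z\mapsto(\operatorname{arcsinh}\sqrt z)^2$ at $z=\sinh^2y$ is $2y/\sinh2y$, which decreases. This function is therefore concave, and since it vanishes at $0$ it is subadditive. This yields (12). Inequality (11) follows from the case $R=R'=0$ of (12) and the triangle inequality.

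We next introduce the functions from which $\alpha$ and $\beta$ will be built. For $0\le r\le1$ let $A(r)=2r$ and $B(r)=0$. For $r\ge1$ let
$$A(r)=r+\sqrt r,\qquad B(r)=r^2+\tfrac23r^{3/2}-r-\tfrac23 .$$
Both functions are continuous and nonnegative, and $B$ is convex. For $r\ne1$,
$$1\le A'\le2,\qquad(A^2+B)'=4A .\tag{14}$$

**Lemma 5.** *For all $r,\delta\ge0$,*
$$\rho(e^r\delta)^2\le\tfrac{15}2\delta^2+4B(r).$$

Substituting $\sinh s=e^r\delta/2$, we must show that $V\le B$, where
$$V(r)=\max_{s\ge0}\Bigl(s^2-\tfrac{15}2e^{-2r}\sinh^2s\Bigr).$$
Since $e^2<15/2$, we have $V=0$ on $[0,1]$.

For $r\ge1$ put $x=\sqrt r-1$ and
$$m=\tfrac12B'(r)=r+\tfrac x2=1+\tfrac52x+x^2,$$
using the right derivative at $r=1$. The function $(1+\frac52x+x^2)e^{-x}$ is largest on $[0,\infty)$ at $x=1$, where it equals $9/(2e)<7/4$. Since $m\ge1$, it follows that
$$\tfrac{15}4\sinh2m=\tfrac{15}8(1-e^{-4m})e^{2r+x}\ge\tfrac74e^xe^{2r}>me^{2r}.\tag{15}$$
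A positive maximizer $s$ in the definition of $V(r)$ satisfies
$$\tfrac{15}4\sinh2s=se^{2r}.\tag{16}$$
As $s^{-1}\sinh2s$ is increasing, (15) and (16) show that every maximizer has $s<m$. Hence $V$ is locally Lipschitz on $[1,\infty)$. At a point of differentiability, with $s$ a maximizer, (16) gives
$$V'(r)=15e^{-2r}\sinh^2s=2s\tanh s\le2m=B'(r),$$
and this is also valid when $s=0$. Integrating from $1$ proves the lemma.

We can now establish the upper bound in the Theorem. Take
$$L=2\sqrt2,\qquad\alpha=\sqrt2\,A,\qquad\beta=\sqrt{2B},\qquad\psi=\alpha^2+\beta^2 .$$
By (14), $\psi'=8A$ and
$$\psi(r+u)\le\psi(r)+8A(r)u+8u^2=(\alpha(r)+Lu)^2+\beta(r)^2,$$
which is (5). Since $A'\ge1$ and $B$ is convex, (6) will follow from
$$d(a,a')^2\le8\varphi_\kappa(\delta)+2(R-R')^2+4B(\bar R).\tag{17}$$

We first show that (17) holds, for any $\kappa\le1$, when $\bar R$ or $\delta$ is large. The function $\rho(\delta)$ is bounded by an absolute multiple of $\delta^{1/4}$. Young's inequality therefore gives $4\bar R\rho(\delta)\le\delta+C_0\bar R^{4/3}$ for an absolute constant $C_0$. By (10) and (11),
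$$d(a,a')^2\le4\bar R^2+C_0\bar R^{4/3}+4\delta .$$
On the other hand, (2) gives $8\varphi_\kappa(\delta)\ge16\delta-32$, and $B(r)\ge r^2+\frac23r^{3/2}-r-\frac23$ for all $r\ge0$. So the right side of (17) exceeds the left side by at least
$$12\delta+\tfrac83\bar R^{3/2}-C_0\bar R^{4/3}-4\bar R-35 .$$
There is an absolute constant $H$ such that this is positive whenever $\max(\bar R,\delta)\ge H$.

Now choose $c\in(1,\sqrt2]$ so close to $1$ that, with $\kappa=\sqrt{c^2-1}$,
$$\tfrac{15}2e^{2(c-1)H}\le\frac8{1+\kappa H/2}.\tag{18}$$
Fix $b_0\in(1,c)$, and then $\tau_0$ with $b_0\coth(b_0\tau_0)\le c$. None of these choices depends on $X$.

Suppose that $-b_0^2\le K\le-1$ and $\tau\ge\tau_0$. By Lemma 4, $g_\tau$ has curvature at least $-\kappa^2$. If $\bar R,\delta\le H$, then (12), Lemma 5, (18) and (2) give
$$\begin{aligned}d(a,a')^2&\le2(R-R')^2+\tfrac{15}2e^{2(c-1)\bar R}\delta^2+4B(\bar R)\\&\le2(R-R')^2+8\varphi_\kappa(\delta)+4B(\bar R).\end{aligned}$$
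Thus (17) holds in all cases, and Lemma 3 yields $\Lambda(X)\le2\sqrt2$.

The matching lower bound comes from trees. To place them in $X$ we use the following standard fact about broken geodesics.

**Lemma 6.** *Let $X$ be a Hadamard manifold of dimension at least $2$ with $K\le-1$. Let $T$ be the vertex set of a finite tree with positive edge lengths, equipped with its path metric. For every $\varepsilon>0$ there are $M>0$ and $J:T\to X$ such that*
$$(1-\varepsilon)M\,d_T(v,w)\le d(Jv,Jw)\le M\,d_T(v,w).$$
*Hence $\Lambda(T)\le\Lambda(X)$ and $\Lambda_2(T)\le\Lambda_2(X)$.*

Let $k\ge2$ bound the degrees of the vertices. Starting from a root, realize each edge as a geodesic segment $M$ times as long, in such a way that edges with a common vertex meet at an angle of at least $2\pi/k$. Two dimensions suffice for this.

Write $(x|z)_y=\frac12(d(x,y)+d(y,z)-d(x,z))$. For adjacent edges $xy$ and $yz$, comparison with $\mathbb H^2$ gives
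$$\cosh d(x,z)\ge\sin^2(\pi/k)\cosh\bigl(d(x,y)+d(y,z)\bigr).$$
So $(x|z)_y\le c_1$, with $c_1$ independent of $M$. Moreover $X$ is Gromov hyperbolic [BH, Ch. III.H]: for some constant $c_2$ and all points,
$$(x|z)_y\ge\min\{(x|w)_y,(w|z)_y\}-c_2 .$$

Take $M$ so large that all edges are longer than $2(c_1+c_2)$. Let $x_0,x_1,\dots$ be the images of the vertices of a simple path. We claim that $(x_0|x_{i+1})_{x_i}\le c_1+c_2$ for each $i\ge1$. This is clear for $i=1$. If it holds for $i$, then
$$(x_0|x_i)_{x_{i+1}}=d(x_i,x_{i+1})-(x_0|x_{i+1})_{x_i}>c_1+c_2 .$$
Since $(x_i|x_{i+2})_{x_{i+1}}\le c_1$, hyperbolicity gives $(x_0|x_{i+2})_{x_{i+1}}\le c_1+c_2$, as claimed. It follows that $d(x_0,x_j)$ differs from the length of the broken geodesic by at most $2j(c_1+c_2)$. Letting $M$ be large proves the lemma.

Consider now the rooted tree $T$ with unit edges in which every vertex other than a leaf has $k$ children, and every leaf is at distance $N$ from the root. For a leaf $a$, let $a_i$ be its ancestor at distance $i$, so that $a_0=a$. Let $(\mathbf e_v)_{v\in T}$ be an orthonormal basis of a Euclidean space, and define
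$$f(a)=\sum_{i=0}^{N-1}\sqrt{4i+2}\ \mathbf e_{a_i}.$$
This is the usual Euclidean embedding of an ultrametric. If $d_T(a,a')=2j$, then
$$|f(a)-f(a')|^2=2\sum_{i<j}(4i+2)=4j^2,$$
so $f$ is an isometry on the leaves.

Let $F$ be an $L$-Lipschitz extension of $f$ to $T$. Choose a leaf $a$ uniformly at random, and for $0\le i,j<N$ put
$$w_i=\mathbf e_{a_i}-\frac1k\sum_{v\text{ child of }a_{i+1}}\mathbf e_v,\qquad D_{ij}=\mathbb E\,\langle F(a_j)-F(a_{j+1}),w_i\rangle .$$
For each $a$, the vectors $w_i$ are orthogonal and have norm at most $1$. The inequalities of Jensen and Bessel give
$$\sum_iD_{ij}^2\le L^2 .\tag{19}$$
The conditional mean of $w_i$ given $a_{i+1}$ is zero, so $\mathbb E\langle F(a_{i+1}),w_i\rangle=0$. Therefore
$$\sum_{j\le i}D_{ij}=\mathbb E\langle f(a),w_i\rangle=\Bigl(1-\frac1k\Bigr)\sqrt{4i+2}.$$
As in the proof of Hardy's inequality, we apply Cauchy–Schwarz with weights. Since $\sum_{j\le i}(2j+1)=(i+1)^2$, we get
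$$\Bigl(1-\frac1k\Bigr)^2\frac{4i+2}{(i+1)^2}\le\sum_{j\le i}\frac{D_{ij}^2}{2j+1}.$$
Summing over $i$ and using (19), we obtain
$$\Bigl(1-\frac1k\Bigr)^2\sum_{i<N}\frac{4i+2}{(i+1)^2}\le L^2\sum_{j<N}\frac1{2j+1}.\tag{20}$$
The two sums are $4\log N+O(1)$ and $\frac12\log N+O(1)$. Letting $k$ and $N$ tend to infinity, we conclude from Lemma 6 that
$$\Lambda_2(X)\ge2\sqrt2\tag{21}$$
for every Hadamard manifold of dimension at least $2$ with $K\le-1$. The Theorem is proved.

We add some consequences of the argument. Every finite subset of infinite-dimensional real hyperbolic space lies in a copy of some $\mathbb H^n$. By Lemma 1, the constant of that space is also $2\sqrt2$. Similarly, Lemmas 1 and 6 show that every metric tree $T$ has $\Lambda(T)\le2\sqrt2$. By (20), this bound is sharp for the class of trees.

We have not computed the largest admissible $b_0$. A simpler choice of $\alpha$ and $\beta$, however, handles arbitrary pinching at a small cost. Suppose that the spheres have curvature at least $-\kappa^2$, and that in the notation (4)
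$$d(a,a')\le R+R'+\sigma,\qquad\sigma^2\le\Gamma\varphi_\kappa(\delta),$$
for a constant $\Gamma>0$. Take $L^2=8+\Gamma$ and $\alpha(r)=\beta(r)=Lr/2$. Then (5) is immediate, and Cauchy–Schwarz gives
$$d(a,a')^2\le\frac{L^2}8(R+R')^2+\frac{L^2}\Gamma\sigma^2\le\beta(R)^2+\beta(R')^2+L^2\varphi_\kappa(\delta),$$
which implies (6).

On a Hadamard surface the spheres are circles, so we may take $\kappa=0$, $\sigma=\delta$ and $\Gamma=1$. If instead $-b^2\le K\le-1$, Lemma 4 allows $\kappa=\sqrt{b^2-1}$ and $\sigma=\rho(\delta)$. In that case (2) and (10) allow $\Gamma=1+\sqrt6\,\kappa/2$. Lemma 3 and (21) thus give the following.

**Corollary.** *Every Hadamard surface $X$ satisfies $\Lambda(X)\le3$. Every Hadamard manifold $X$ of dimension at least $2$ with $-b^2\le K\le-1$ satisfies*
$$8\le\Lambda_2(X)^2\le\Lambda(X)^2\le9+\sqrt{\tfrac32(b^2-1)} .$$

For example, taking $b=2$, the constants of all rank one symmetric spaces of noncompact type lie between $2.82$ and $3.34$.

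The Theorem also applies to maps between hyperbolic spaces. Let $\mathcal L(C)$ be the least number such that, for all $n$ and $m$, every $C$-Lipschitz map from a subset of $\mathbb H^n$ to $\mathbb H^m$ has an $\mathcal L(C)$-Lipschitz extension. Valentine [V] proved that there is no loss for $C\ge1$. The case $C<1$ is studied in [GK] and [G], where the aim is to keep the extension contracting. We obtain
$$\mathcal L(C)\le2\sqrt2\,C,\qquad\lim_{C\to0}\frac{\mathcal L(C)}C=2\sqrt2 .$$

The inequality follows by rescaling the target. For the limit, let $L<2\sqrt2$. By (20) and Lemma 6, there is a 1-Lipschitz map $f$ from a finite subset of $\mathbb H^2$ into some $\mathbb R^m$ with no $L$-Lipschitz extension. Identify $\mathbb R^m$ with a tangent space of $\mathbb H^m$. For fixed $\varepsilon\in(0,1)$ and small $C$, the map $\exp((1-\varepsilon)Cf)$ is $C$-Lipschitz. Since $\exp^{-1}$ is 1-Lipschitz, it follows that $\mathcal L(C)\ge(1-\varepsilon)CL$.

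Earlier bounds were obtained by two other methods. Coverings and random partitions give extension theorems for trees, surfaces and pinched manifolds, and they apply to Banach targets as well; see [M], [LN], [LSc], [BB], and [Ba] for explicit constants. The second method is due to Ball [B] and was extended to Hadamard targets by Mendel and Naor [MN]. It bounds $\Lambda(X)$ by an absolute multiple of the Markov type 2 constant of $X$. Naor, Peres, Schramm and Sheffield [NPSS] bound that constant by $30$ for trees, remarking that $8$ is possible, and by a function of the dimension and the curvature bounds for pinched manifolds. For planar metrics it is bounded in [DLP]. These results establish finiteness for wide classes of spaces, but do not identify the optimal extension constants found here.

**References**

[B] K. Ball, *Markov chains, Riesz transforms and Lipschitz maps*, Geom. Funct. Anal. **2** (1992), 137–172.

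[Ba] G. Basso, *Lipschitz extension theorems with explicit constants*, Anal. Geom. Metr. Spaces (2024), arXiv:2310.13554.

[BB] A. Brudnyi and Yu. Brudnyi, *A universal Lipschitz extension property of Gromov hyperbolic spaces*, Rev. Mat. Iberoam. **23** (2007), 861–896.

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[DLP] J. Ding, J. R. Lee and Y. Peres, *Markov type and threshold embeddings*, Geom. Funct. Anal. **23** (2013), 1207–1229.

[FH] J. Faraut and K. Harzallah, *Distances hilbertiennes invariantes sur un espace homogène*, Ann. Inst. Fourier **24** (1974), 171–217.

[G] F. Guéritaud, *Uniform Lipschitz extension in bounded curvature*, arXiv:1911.08186.

[GK] F. Guéritaud and F. Kassel, *Maximally stretched laminations on geometrically finite hyperbolic manifolds*, Geom. Topol. **21** (2017), 693–840.

[K] M. D. Kirszbraun, *Über die zusammenziehende und Lipschitzsche Transformationen*, Fund. Math. **22** (1934), 77–108.

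[LN] J. R. Lee and A. Naor, *Extending Lipschitz functions via random metric partitions*, Invent. Math. **160** (2005), 59–95.

[LS] U. Lang and V. Schroeder, *Kirszbraun's theorem and metric spaces of bounded curvature*, Geom. Funct. Anal. **7** (1997), 535–560.

[LSc] U. Lang and T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005), 3625–3655.

[M] J. Matoušek, *Extension of Lipschitz mappings on metric trees*, Comment. Math. Univ. Carolin. **31** (1990), 99–104.

[MN] M. Mendel and A. Naor, *Spectral calculus and Lipschitz extension for barycentric metric spaces*, Anal. Geom. Metr. Spaces **1** (2013), 163–199.

[NPSS] A. Naor, Y. Peres, O. Schramm and S. Sheffield, *Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces*, Duke Math. J. **134** (2006), 165–197.

[P] P. Petersen, *Riemannian Geometry*, 3rd ed., Springer, 2016.

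[V] F. A. Valentine, *Contractions in non-Euclidean spaces*, Bull. Amer. Math. Soc. **50** (1944), 710–713.
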